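\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\LR}{L^{\mathrm{RW}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\Ex}{\mathsf E}
\newcommand{\Add}{\mathsf{Add}}
\newcommand{\Del}{\mathsf{Del}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\localheading}[1]{\par\medskip\textit{#1}\hspace{0.5em}\ignorespaces}

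\begin{document}
\title[Exclusion on arbitrary weighted graphs]{Local Equilibrium and Cutoff
Profiles for the Symmetric Exclusion Process on Arbitrary Weighted Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local equilibrium theorem for the symmetric exclusion process on a
finite weighted graph, with an explicit error and constants that do not depend
on the graph. The law of the process is compared in $L^2$ with a product
measure, conditioned on the particle number, whose parameters solve the heat
equation. Chen's theorem for tori at positive density thereby extends to every
connected weighted graph, and on tori to every number of particles. The total
variation distance is asymptotically $2\Phi(\sqrt q/2)-1$, where $q$ is the
normalized squared norm of the heat profile. In particular, at positive density
there is cutoff with a Gaussian profile on all vertex-transitive graphs,
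including hypercubes and transitive expanders. On arbitrary graphs at positive
density we show that cutoff is equivalent to the product condition. We also
prove Oliveira's conjecture that $k$ exclusion particles mix at least as fast,
up to a universal factor, as $k$ independent walks.

The proofs combine a bound on all centered moments of a Strong--Rayleigh
measure by its covariance matrix with an energy estimate that treats all chaos
degrees at once.
\end{abstract}
\maketitle

\section{Model, normalization, and main results}

Let $V$ be a set of $n\ge2$ sites with symmetric conductances $w_{xy}\ge0$
whose support is connected. Put
\[
 (\LR f)(x)=\sum_yw_{xy}[f(x)-f(y)],\qquad P_t=e^{-t\LR},\qquad \bar P_t=P_t-J,
\]
where $J$ is the orthogonal projection onto constants. Let $\gamma$ be the
smallest nonzero eigenvalue of $\LR$. The symbol $\|\cdot\|$ denotes the
$\ell^2$ norm in counting measure. We use two one-particle time scales:
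\[
 t_2=\min\{t\ge0:\bar p(t)\le1/n\},\quad\text{where }
 \bar p(t)=\max_x\|\bar P_t\one_x\|^2,
 \qquad\text{and}\qquad t_\circ=\frac{\log n}{2\gamma}.
\]
Thus $t_2$ is the $L^2$ mixing time of one particle, and $t_2\le t_\circ$.

Let $\tau_{xy}$ be the transposition of $x$ and $y$. For functions on subsets
of $V$, set
\[
 (Lf)(A)=\sum_{\{x,y\}}w_{xy}[f(A)-f(\tau_{xy}A)],\qquad T_t=e^{-tL}.
\]
The exclusion process with $k$ particles is the restriction of $T_t$ to
$k$-sets. We identify a $k$-set $\eta$ with its occupation variables
$(\eta_x)$. By particle--hole symmetry we always take $1\le k\le n/2$, and we
write $\rho=k/n$ and $\chi=\rho(1-\rho)$. The stationary law $\pi$ is uniform
on $k$-sets, and $\|\cdot\|_\pi$ is the norm of $L^2(\pi)$. For an initial
$k$-set $S$, let $\mu_t^S$ be the law at time $t$, and put
\[
 h_t^S=\frac{\dd\mu_t^S}{\dd\pi},\qquad d^S(t)=\|\mu_t^S-\pi\|_{\TV},\qquad
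 \tmix(\varepsilon)=\min\{t:\max_Sd^S(t)\le\varepsilon\}.
\]
We write $\tmix^{\mathrm{RW}}$ for the case $k=1$. The one-site marginals of
$\mu_t^S$ are $u_t=P_t\one_S$. Define
\[
 m_t=u_t-\rho,\qquad a_t=m_t/\sqrt\chi,\qquad q^S(t)=\|a_t\|^2 .
\]
Then $q^S(0)=n$, and $e^{2\gamma t}q^S(t)$ is nonincreasing. We drop the
superscript $S$ when it is fixed.

\begin{definition}[Heat-profile tilt]
For $t>0$, let $g_t^S$ be the density with respect to $\pi$ of the product
measure $\bigotimes_x\mathrm{Bernoulli}(u_t(x))$ conditioned on having $k$
particles.
\end{definition}

\begin{theorem}[Local equilibrium]\label{thm:main}
Fix $K\ge1$ and $\theta\in(0,1/2]$. There are $C=C(K,\theta)$ and
$c=c(\theta)>0$ such that the following holds for every graph, every $k$ and
every $S$. Let $t\ge C/\gamma$ satisfy $q^S(t)\le K$, and assume one of
\begin{itemize}
\item[(A)] $t_2\le(1-\theta)t$;
\item[(B)] $k\ge n^\theta$ and $t\ge(1-\theta^2/320)\,t_\circ$.
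\end{itemize}
Then $\|h_t^S\|_\pi\le C$ and
\[
 \|h_t^S-g_t^S\|_\pi\le Ce^{-c\gamma t}.
\]
\end{theorem}

At $t=(\log n+s)/(2\gamma)$ we always have $q^S(t)\le e^{-s}$. Hence (B) gives
local equilibrium at this time, with error $O(n^{-c})$, uniformly in $S$ and
\emph{with no assumption on the graph}.

In asymptotic statements the graph, $k$ and $t$ vary along a sequence. Let
$\Phi$ be the standard normal distribution function, and put $c_0=1/1280$.

\begin{theorem}[Gaussian profile]\label{thm:profile}
Suppose that $\gamma t\to\infty$ and that one of the following holds:
\begin{itemize}
\item[(A$'$)] $t\ge3t_2$;
\item[(B$'$)] $k\ge n^{1-c_0}$ and $t\ge(1-c_0)t_\circ$.
\end{itemize}
Then
\begin{equation}\label{eq:profile}
 \max_S\Bigl|d^S(t)-\Bigl(2\Phi\bigl(\tfrac12\sqrt{q^S(t)}\bigr)-1\Bigr)\Bigr|
 \longrightarrow0 .
\end{equation}
\end{theorem}

These two theorems contain the main theorem of Chen \cite[Theorem 1.3]{Chen},
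which concerns the torus $\mathbb Z_N^D$ with $D\ge2$ fixed, $\rho$ bounded
below, and $t=(\log n+s)/(2\gamma)$; see Remark \ref{rem:chen}. On tori the
restrictions on dimension and density disappear, and the range of times grows.

\begin{corollary}[Tori at all densities]\label{cor:torus}
Fix $D\ge1$, let $V=\mathbb Z_N^D$ with unit nearest-neighbor conductances, and
let $N\to\infty$. Then \eqref{eq:profile} holds for arbitrary $k=k_N$ whenever
$t/N^2\to\infty$. If $k\to\infty$ and $k/n\to0$, then for every $s\in\mathbb R$,
\[
 \max_Sd^S\Bigl(\frac{\log k+s}{2\gamma}\Bigr)\longrightarrow
 2\Phi\bigl(\sqrt{D/2}\;e^{-s/2}\bigr)-1 .
\]
\end{corollary}

Put $q^\star(t)=\max_Sq^S(t)$, and define $t_\star$ by $q^\star(t_\star)=1$.

\begin{corollary}[Vertex-transitive graphs]\label{cor:transitive}
Consider vertex-transitive weighted graphs with $k\to\infty$. Assume that
$k\ge n^{1-c_0/2}$ or that $\log k\ge7\gamma t_2$. Then
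\[
 \frac{\log(k/2\pi)}{2\gamma}\le t_\star\le\frac{\log n}{2\gamma},
\]
there is cutoff at $t_\star$ with window $1/\gamma$, and for every fixed $s$,
\[
 \max_Sd^S(t_\star+s/\gamma)=
 2\Phi\bigl(\tfrac12\sqrt{q^\star(t_\star+s/\gamma)}\bigr)-1+o(1).
\]
\end{corollary}

So at positive density every growing sequence of transitive graphs has cutoff
at $t_\circ$ with a Gaussian profile. For example, on the hypercube $\{0,1\}^D$
with unit conductances and $k=n/2$, a facet attains $q^S(t)=ne^{-2\gamma t}$.
The worst-case distance at time $(D\log2+s)/4$ therefore tends to
$2\Phi(e^{-s/2}/2)-1$ as $D\to\infty$.

The last two results hold with no hypothesis on the graph or on the time.

\begin{theorem}[Cutoff window]\label{thm:window}
There is an absolute constant $C$ such that, for every graph, every $k$, $S$,
$t$, and every $\varepsilon\in(0,1/2)$,
\[
 d^S(t)\le1-\varepsilon\quad\Longrightarrow\quad
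 \|h^S_{t+\tau}-1\|_\pi\le\varepsilon,\qquad
 \text{where }\tau=\frac C\gamma\log\frac1{\rho\varepsilon}.
\]
Consequently, if $\rho$ is bounded below, cutoff occurs if and only if
$\gamma\,\tmix(1/4)\to\infty$.
\end{theorem}

\begin{theorem}[Comparison with independent particles]\label{thm:oliveira}
There is an absolute constant $C$ such that, for every graph, every $k$ and
every $\varepsilon\in(0,1)$,
\[
 \tmix(\varepsilon)\le C\,\tmix^{\mathrm{RW}}\bigl(\varepsilon/(4k)\bigr).
\]
For $\varepsilon\le1/4$, the right side is at most $8C$ times the
$\varepsilon$-mixing time of $k$ independent walks.
\end{theorem}

\begin{remark}[What is not proved]
One would like to identify the worst-case profile on every graph for every
$k\to\infty$. We fall short of this. The profile is not always Gaussian, as the
complete graph with $k=O(\sqrt n)$ shows \cite{OS}. Mixing in total variation
may also occur before (A) or (B) applies, for instance for few particles on an
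expander. In such cases we obtain only Theorems \ref{thm:window} and
\ref{thm:oliveira}. The numerical constants above are not optimized.
\end{remark}

\section{Sketch of the proof}

The main object is the family $v_t$ of correlation functions centered at the
moving profile $u_t$. On the slice of $k$-sets only the harmonic part of $v_t$
matters. We show that this part is small in all positive degrees at once.

\localheading{Static bound (Section \ref{sec:SR}).}
For any Strong--Rayleigh law, the squared $\ell^2$ norm of the degree-$r$
centered correlations is at most $(e\|M\|_{\HS})^r$, where $M$ is the
normalized off-diagonal covariance matrix up to sign. This controls $v_s$ with
a small exponential weight in the degree as soon as $\|M_s\|_{\HS}$ is bounded.

\localheading{Dynamic bound (Section \ref{sec:dynamic}).}
A Duhamel formula bounds $\|M_s\|_{\HS}$ by one-particle quantities. The
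equation for $v_t$ is the exclusion equation plus terms involving gradients of
$a_t$. A Caccioppoli inequality absorbs these terms into the Dirichlet form, so
the degree-linear spectral gap lets the weight grow exponentially in time.

\localheading{Assembly (Sections \ref{sec:tilt} and \ref{sec:completion}).}
A large weight forces $h_t$ to be close to $g_t$. The hypotheses of the dynamic
bound follow from log-convexity in case (A), and from the two-constants theorem
of complex analysis in case (B).

\subsection{Connections with prior literature}

Lacoin proved cutoff and found the Gaussian profile on the circle
\cite{Lac1,Lac2}, using an exponential tilt of equilibrium. The closest work to
ours is Chen's treatment of higher-dimensional tori at positive density
\cite{Chen}; an earlier preprint \cite{Chen21} considers graphs converging to a
compact metric measure space. We take three ideas from \cite{Chen}: applying
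the arithmetic--geometric mean inequality to the roots of a Strong--Rayleigh
polynomial, propagating an exponential weight in the chaos degree, and writing
the pair correlation by Duhamel's formula. The new steps are the weighted
summation in Theorem \ref{thm:SR}, the pair bound of Proposition
\ref{prop:pair}, and the propagation of the weight around the moving profile in
Proposition \ref{prop:weight}. They replace all the lattice estimates of
\cite{Chen}. The functions $v_t$ and their equation are classical \cite{DP},
and comparison with a moving product measure goes back to Yau's relative
entropy method \cite{Yau}.

Hermon, Kozma and Salez \cite{HKS} proved cutoff at $(1+o(1))t_\circ$ for
$k=n^{1-o(1)}$, assuming that $n\max_xP_{u/\gamma}(x,x)$ stays bounded for each
$u>0$. They do not obtain the profile, and they leave expanders and the
hypercube open. Their comparison of Dirichlet forms builds on the octopus
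inequality \cite{CLR} and on \cite{AK}. Alon \cite{Alon} used it to prove the
degree-linear gap on all graphs and to deduce $\tmix(1/4)=O(t_\circ)$. Lemma
\ref{lem:gap} is a case of Alon's result, and we include a short proof along
the same lines.

With reservoirs, the equivalence of cutoff and the product condition is due to
Salez \cite{Salez}; Theorem \ref{thm:window} is a conservative counterpart.
The comparison in Theorem \ref{thm:oliveira} was conjectured by Oliveira
\cite{Oli}. Hermon and Pymar \cite{HP,HP2} proved it in several regimes, and
Alon's bound gives it for $k\ge n^{\Omega(1)}$.

\section{Chaos coordinates and the linear gap}

Let $\mathcal A$ be the space of real functions on subsets of $V$, with the
counting inner product and the commutative product
$(fg)(A)=\sum_{B\subseteq A}f(B)g(A\setminus B)$. Write $f^{[r]}$ for the
restriction of $f$ to $r$-sets. By Cauchy--Schwarz,
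\begin{equation}\label{eq:product}
 \|f^{[i]}g^{[j]}\|\le\tbinom{i+j}{i}^{1/2}\|f^{[i]}\|\,\|g^{[j]}\| .
\end{equation}
Let $\xi_x\in\mathcal A$ equal $1$ at $\{x\}$ and $0$ elsewhere, so that
$\xi_x^2=0$. For $a\in\mathbb R^V$ put $\Ex_a=\prod_x(1+a(x)\xi_x)$. Then
\[
 \Ex_a(A)=\prod_{x\in A}a(x),\qquad \Ex_a\Ex_{a'}=\Ex_{a+a'},\qquad
 \|\Ex_a^{[r]}\|^2\le\|a\|^{2r}/r! .
\]

Let $\Add$ be multiplication by $\xi=\sum_x\xi_x$. Its adjoint is
$\Del f(B)=\sum_{x\notin B}f(B+x)$, where $B+x=B\cup\{x\}$. Direct counting gives
\begin{equation}\label{eq:commutator}
 \Del\,\Add-\Add\,\Del=n-2j\qquad\text{in degree }j .
\end{equation}
Call $f$ \emph{harmonic} if $\Del f=0$. By \eqref{eq:commutator}, harmonic
functions vanish in degrees above $n/2$. Let $\Pi$ be the orthogonal projection
onto harmonic functions. Its kernel is the ideal $\xi\mathcal A$, so
$\Pi(fg)=\Pi(f\,\Pi g)$. Each $\tau_{xy}$ acts on $\mathcal A$ as an isometric
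automorphism fixing $\xi$. Hence $L$ and $T_t$ commute with $\Pi$.

Put $\omega_x=(\eta_x-\rho)/\sqrt\chi$. For $f\in\mathcal A$ and a law $\mu$ on
$k$-sets, define
\[
 \widehat f=\sum_Af(A)\prod_{x\in A}\omega_x,\qquad
 G^\mu(A)=\E_\mu\prod_{x\in A}\omega_x .
\]
Self-duality of the exclusion process reads $G^{\mu T_t}=T_tG^\mu$.

We use the standard harmonic decomposition of the slice; see \cite{Filmus} or
\cite[Lemmas 4.1, 4.2 and 4.4]{Chen}. If $f$ is harmonic of degree $r$, then
$\widehat f(\eta)=\chi^{-r/2}\sum_{A\subseteq\eta}f(A)$, which vanishes on the
slice when $r>k$. The resulting spaces for $0\le r\le k$ are orthogonal and span
$L^2(\pi)$. With $(m)_j$ the falling factorial,
\begin{equation}\label{eq:alpha}
 \|\widehat f\|_\pi^2=\|f\|^2/\alpha_r,\qquad
 \alpha_r=\frac{\chi^r\,(n)_{2r}}{(k)_r\,(n-k)_r}.
\end{equation}
Since $\E_\mu\widehat f=\langle G^\mu,f\rangle$, it follows that
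\begin{equation}\label{eq:density}
 \frac{\dd\mu}{\dd\pi}=\sum_{r=0}^k\alpha_r\,\bigl(\Pi G^{\mu,[r]}\bigr)^\wedge .
\end{equation}
For $j\le m$ we have
$0\le\log(m^j/(m)_j)\le-m\int_0^{j/m}\log(1-x)\dd x\le j^2/m$. Therefore
\begin{equation}\label{eq:alphabound}
 |\log\alpha_r|\le2r^2/k\le2r\qquad(0\le r\le k).
\end{equation}

The Dirichlet form is
\[
 \mathcal E(f)=\langle f,Lf\rangle
 =\sum_{\{x,y\}}w_{xy}\sum_{B\not\ni x,y}\bigl(f(B+x)-f(B+y)\bigr)^2 .
\]

\begin{lemma}[Linear gap; cf.\ {\cite[Theorem 1.7]{Alon}}]\label{lem:gap}
If $f$ is harmonic of degree $r$, then $\mathcal E(f)\ge\frac18r\gamma\|f\|^2$.
\end{lemma}

\begin{proof}
For a symmetric stochastic matrix $Q$, let
$L_Q=\sum_{\{x,y\}}Q(x,y)(I-\tau_{xy})$ and
$O_x=\sum_{y\ne x}Q(x,y)(I-\tau_{xy})$. The octopus inequality
\cite[Theorem 2.3]{CLR} states that, as quadratic forms,
\[
 \sum_{\{y,z\}\not\ni x}Q(x,y)Q(x,z)(I-\tau_{yz})\le(1-Q(x,x))\,O_x .
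\]
Adding $Q(x,x)O_x$ and summing over $x$ gives $L_{Q^2}\le2L_Q$. Apply this $j$
times, starting from $Q=I-2^{-j}t\LR$, and let $j\to\infty$. We obtain
$L_{P_t}\le tL$, which is \cite[Proposition 3]{HKS}.

Now take $t=3/\gamma$ and $Q=P_t$, so that $\|Q-J\|_{\mathrm{op}}=e^{-3}$. We may
assume $r\le n/2$. For $|B|=r-1$, the function
$f_B(x)=\one_{\{x\notin B\}}f(B+x)$ has sum zero, and
$\sum_B\|f_B\|^2=r\|f\|^2$. Hence
\begin{align*}
 \langle f,L_Qf\rangle
 &=\sum_Af(A)^2\bigl(r-\langle\one_A,Q\one_A\rangle\bigr)
   -\sum_B\sum_{x\ne y}Q(x,y)f_B(x)f_B(y)\\
 &\ge\bigl(r-r^2/n-e^{-3}r\bigr)\|f\|^2-\sum_B\langle f_B,Qf_B\rangle
 \ge r\bigl(\tfrac12-2e^{-3}\bigr)\|f\|^2 .
\end{align*}
It remains to note that $(\frac12-2e^{-3})/3>\frac18$.
\end{proof}

\section{A Strong--Rayleigh moment bound}\label{sec:SR}

A law $\mu$ on subsets of $V$ is \emph{Strong--Rayleigh} if
$\E_\mu\prod_xz_x^{\eta_x}\ne0$ whenever all $\operatorname{Im}z_x>0$. We use the
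following facts from \cite{BBL}. Point masses are Strong--Rayleigh. The property
is preserved by marginals, by limits, and by symmetric exclusion with any
conductances \cite[Proposition 5.1]{BBL}. It implies that the $\eta_x$ are
pairwise negatively correlated. In particular $\mu_t^S$ and $\pi$ are
Strong--Rayleigh.

For such a law on $k$-sets, put $u(x)=\E_\mu\eta_x$, $a=(u-\rho)/\sqrt\chi$, and
\[
 v(A)=\E_\mu\prod_{x\in A}\frac{\eta_x-u(x)}{\sqrt\chi},\qquad
 M(x,y)=-v(\{x,y\})\ge0\quad(x\ne y),\qquad M(x,x)=0 .
\]
Then $G^\mu=\Ex_a\,v$.

\begin{theorem}[All-degree moment bound]\label{thm:SR}
If $\mu$ is Strong--Rayleigh, then $\|v^{[r]}\|^2\le(e\|M\|_{\HS})^r$ for all $r$.
\end{theorem}

\begin{proof}
The cases $r\le1$ are trivial, so let $|A|=r\ge2$.

\localheading{Real roots.}
For numbers $b_x>0$, consider
\[
 p(z)=\E_\mu\prod_{x\in A}\Bigl(z+b_x\frac{\eta_x-u(x)}{\sqrt\chi}\Bigr).
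\]
Put $\zeta_x=z\sqrt\chi/b_x-u(x)$. For nonreal $z$, the value $p(z)$ is a
nonzero multiple of $\E_\mu\prod_{x\in A}(1+1/\zeta_x)^{\eta_x}$. The numbers
$1+1/\zeta_x$ all lie in the upper half-plane or all in the lower one, so
$p(z)\ne0$. Thus $p(z)=\prod_{j\le r}(z+\lambda_j)$ with real $\lambda_j$.
Comparing coefficients gives
\[
 \sum_j\lambda_j=0,\qquad\sum_j\lambda_j^2=\sum_{x,y\in A}b_xb_yM(x,y),\qquad
 \prod_j\lambda_j=v(A)\prod_{x\in A}b_x .
\]

\localheading{Choice of weights.}
Let $M_+$ be obtained by adding $\delta>0$ to each off-diagonal entry of $M$.
Let $\psi>0$ be its Perron eigenvector, and put
$N(x,y)=M_+(x,y)\psi(x)/\psi(y)$. Every column of $N$ has sum
$\|M_+\|_{\mathrm{op}}$. Choose $b_x^{-2}=\sum_{y\in A}N(x,y)$. Since
\[
 2b_xb_y\le b_x^2\,\psi(x)/\psi(y)+b_y^2\,\psi(y)/\psi(x),
\]
we get $\sum_j\lambda_j^2\le r$. The arithmetic--geometric mean inequality then
gives $\prod_j\lambda_j^2\le1$, that is,
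\[
 v(A)^2\le\prod_{x\in A}\sum_{y\in A}N(x,y).
\]

\localheading{Summation.}
Expand this product, order the points of $A$, and drop their distinctness:
\[
 \|v^{[r]}\|^2\le\frac1{r!}\sum_\sigma\ \sum_{x_1,\dots,x_r\in V}\
 \prod_{i=1}^rN(x_i,x_{\sigma(i)}).
\]
Here $\sigma$ runs over the maps of $\{1,\dots,r\}$ to itself without fixed
points. Fix $\sigma$. If an index $i$ has no preimage, summing over $x_i$ gives
the factor $\|M_+\|_{\mathrm{op}}\le\|M_+\|_{\HS}$ and removes $i$. Repeating
this leaves only cycles. A cycle of length $\ell\ge2$ contributes
$\tr M_+^\ell\le\|M_+\|_{\HS}^\ell$. So each $\sigma$ contributes at most
$\|M_+\|_{\HS}^r$. There are at most $r^r\le e^rr!$ maps. Let $\delta\downarrow0$.
\end{proof}

\begin{corollary}[Mixing from one- and two-point data]\label{cor:warm}
Let $\mu$ be a Strong--Rayleigh law on $k$-sets, and put
$\Lambda=\|a\|+(e\|M\|_{\HS})^{1/2}$. Then for $\tau\ge0$,
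\[
 \Bigl\|\frac{\dd(\mu T_\tau)}{\dd\pi}-1\Bigr\|_\pi
 \le\sum_{r\ge1}\bigl(e^{1-\gamma\tau/8}\Lambda\bigr)^r .
\]
\end{corollary}

\begin{proof}
By \eqref{eq:product} and Theorem \ref{thm:SR}, $\|G^{\mu,[r]}\|\le\Lambda^r$.
Combine this with \eqref{eq:alpha}--\eqref{eq:alphabound}, self-duality and
Lemma \ref{lem:gap}.
\end{proof}

\section{Pair correlations and weight propagation}\label{sec:dynamic}

Let $G_t$, $v_t$ and $M_t$ be the objects attached to $\mu_t^S$. Put
\[
 \Gamma_t(\{x,y\})=w_{xy}(a_t(x)-a_t(y))^2,\qquad
 \Gamma_t(x)=\sum_{y\ne x}\Gamma_t(\{x,y\}).
\]
The identity $\Gamma_t=2a_t\LR a_t-\LR(a_t^2)$ of functions on $V$ gives
\begin{equation}\label{eq:Gamma}
 \int_{s_1}^{s_2}P_{s_2-s}\Gamma_s\dd s=P_{s_2-s_1}(a_{s_1}^2)-a_{s_2}^2,\qquad
 \sum_x\Gamma_t(x)=-q'(t).
\end{equation}

\begin{lemma}[Evolution equation]\label{lem:evolution}
We have $\partial_tv_t=-Lv_t+\mathcal B_tv_t$. Here, with
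$\delta_{xy}=a_t(x)-a_t(y)$,
\[
 (\mathcal B_tf)(A)=-\sum_{\{x,y\}\subseteq A}w_{xy}
 \Bigl[2\delta_{xy}\bigl(f(A\setminus\{y\})-f(A\setminus\{x\})\bigr)
 +\delta_{xy}^2\,f(A\setminus\{x,y\})\Bigr].
\]
Moreover $\Pi\mathcal B_t=\Pi\mathcal B_t\Pi$.
\end{lemma}

\begin{proof}
In $\mathcal A$ we have
\[
 \tau_{xy}\Ex_{a_t}=\Ex_{a_t}\bigl(1-\delta_{xy}(\xi_x-\xi_y)-\delta_{xy}^2\xi_x\xi_y\bigr),
 \qquad
 \partial_t\Ex_{a_t}=-\Ex_{a_t}\sum_{\{x,y\}}w_{xy}\delta_{xy}(\xi_x-\xi_y).
\]
Insert $G_t=\Ex_{a_t}v_t$ into $\partial_tG_t=-LG_t$, and use
$\xi_x\xi_y\,\tau_{xy}f=\xi_x\xi_yf$. This gives the equation with
\[
 \mathcal B_tf=\sum_{\{x,y\}}w_{xy}
 \bigl[\delta_{xy}(\xi_x-\xi_y)(f-\tau_{xy}f)-\delta_{xy}^2\xi_x\xi_yf\bigr].
\]
Evaluation at $A$ yields the stated formula. The last display also shows that
$\mathcal B_t(\xi f)=\xi\,\mathcal B_tf$, so $\mathcal B_t$ preserves $\ker\Pi$.
\end{proof}

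\subsection{The pair estimate}

We have $v_t^{[0]}=1$, $v_t^{[1]}=0$ and $M_0=0$. So Lemma \ref{lem:evolution}
in degree two gives, for $x\ne y$,
\begin{equation}\label{eq:duhamel}
 M_t(x,y)=\int_0^t\sum_{|B|=2}\Gamma_s(B)\,T_{t-s}(B,\{x,y\})\dd s .
\end{equation}
Negative correlation for two particles started from $B$ gives
\begin{equation}\label{eq:negcor}
 T_s(B,\{x,y\})\le(P_s\one_B)(x)\,(P_s\one_B)(y).
\end{equation}

\begin{proposition}[Pair bound]\label{prop:pair}
For an interval $I=[s_1,s_2]\subseteq[0,t]$, put
$R_I=\int_I\bar P_{t-s}\diag(\Gamma_s)\bar P_{t-s}\dd s$. For any partition of
$[0,t]$ into intervals,
\[
 \|M_t\|_{\HS}\le4+4\sum_I\|R_I\|_{\HS}.
\]
Each term satisfies both of the bounds
\begin{align}
 \|R_I\|_{\HS}&\le\int_I(-q'(s))\,\bar p(t-s)\dd s,\label{eq:early}\\
 \|R_I\|_{\HS}&\le e^{-2\gamma(t-s_2)}\sqrt{q(s_1)}\,\|a_{s_1}\|_\infty .
 \label{eq:late}
\end{align}
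\end{proposition}

\begin{proof}
By \eqref{eq:duhamel} and \eqref{eq:negcor}, $M_t$ is entrywise between $0$ and
\[
 X=\int_0^t\sum_{|B|=2}\Gamma_s(B)\,(P_{t-s}\one_B)(P_{t-s}\one_B)^{\mathsf T}\dd s .
\]
In the positive semidefinite order,
\[
 0\le X\le2\int_0^tP_{t-s}\diag(\Gamma_s)P_{t-s}\dd s
 \le4\int_0^tJ\diag(\Gamma_s)J\dd s+4R_{[0,t]}\le4J+4R_{[0,t]} .
\]
The last step uses $\int_0^t\sum_x\Gamma_s(x)\dd s\le q(0)=n$. The
Hilbert--Schmidt norm is monotone on positive semidefinite matrices, which
proves the first claim.

The bound \eqref{eq:early} follows from $\|R_I\|_{\HS}\le\tr R_I$. We also have
$\tr R_I\le e^{-2\gamma(t-s_2)}q(s_1)$. For $f\in\mathbb R^V$, put
$\varphi=\bar P_{t-s_2}f$. Jensen's inequality and \eqref{eq:Gamma} give
\[
 \langle f,R_If\rangle=\int_I\langle\Gamma_s,(P_{s_2-s}\varphi)^2\rangle\dd s
 \le\int_I\langle P_{s_2-s}\Gamma_s,\varphi^2\rangle\dd s
 \le\|a_{s_1}\|_\infty^2\,e^{-2\gamma(t-s_2)}\|f\|^2 .
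\]
Now \eqref{eq:late} follows from
$\|R_I\|_{\HS}^2\le\|R_I\|_{\mathrm{op}}\tr R_I$.
\end{proof}

\subsection{Propagation of the exponential weight}

At a given time $t$, put
$\mathcal W(f)=\sum_Af(A)^2\sum_{\{x,y\}\subseteq A}\Gamma_t(\{x,y\})$.

\begin{lemma}[Caccioppoli inequality]\label{lem:cacc}
Suppose that $\|a_t\|_\infty\le\varepsilon$ and
$\|\LR a_t\|_\infty\le\gamma\varepsilon$. If $f$ is harmonic of degree $r$, then
$\mathcal W(f)\le20\varepsilon^2\mathcal E(f)$.
\end{lemma}

\begin{proof}
Write $a=a_t$ and $Y=\sum_Af(A)^2\sum_{x\in A}\Gamma_t(x)$, so that
$Y\ge2\mathcal W(f)$. Insert $\Gamma_t=2a\LR a-\LR(a^2)$ and sum by parts:
\[
 Y=2\sum_Af(A)^2\sum_{x\in A}a(x)\LR a(x)
 -\sum_{\{x,y\}}w_{xy}\bigl(a(x)^2-a(y)^2\bigr)
 \sum_{B\not\ni x,y}\bigl(f(B+x)^2-f(B+y)^2\bigr).
\]
The first term is at most
$2r\gamma\varepsilon^2\|f\|^2\le16\varepsilon^2\mathcal E(f)$, by Lemma
\ref{lem:gap}. In the second term, factor both differences of squares. By
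Cauchy--Schwarz its absolute value is at most
\[
 2\varepsilon\,\mathcal E(f)^{1/2}(2Y)^{1/2}\le4\varepsilon^2\mathcal E(f)+Y/2 .
\]
Hence $Y/2\le20\varepsilon^2\mathcal E(f)$.
\end{proof}

\begin{proposition}[Weight propagation]\label{prop:weight}
Let $0\le s<t$, $Z\ge1$ and $\varepsilon>0$. Assume that
\begin{itemize}
\item[(i)] $\|a_\sigma\|_\infty\le\varepsilon$ and
 $\|\LR a_\sigma\|_\infty\le\gamma\varepsilon$ for all $\sigma\in[s,t]$;
\item[(ii)] $36\,\varepsilon Z^2\sqrt{1+q(s)}\le1$;
\item[(iii)] $4eZ^2\|M_s\|_{\HS}\le e^{\gamma(t-s)/8}$.
\end{itemize}
Then $\|\Pi v_t^{[r]}\|\le2Z^{-r}$ for every $r\ge0$.
\end{proposition}

\begin{proof}
For $\sigma\in[s,t]$ put $f=\Pi v_\sigma$ and $z=Ze^{-\gamma(t-\sigma)/16}$, and
define
\[
 \mathcal N=\sum_{r\ge0}z^{2r}\|f^{[r]}\|^2,\qquad
 \mathcal D=\sum_{r\ge0}z^{2r}\mathcal E(f^{[r]}).
\]
At $\sigma=s$, Theorem \ref{thm:SR} and (iii) give
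$\mathcal N\le\sum_r4^{-r}=4/3$.

By Lemma \ref{lem:evolution}, $\partial_\sigma f=-Lf+\Pi\mathcal B_\sigma f$. Let
$\lambda=\sum_{|B|=2}\Gamma_\sigma(B)=-q'(\sigma)/2$. Cauchy--Schwarz in the
formula for $\mathcal B_\sigma$ gives
\[
 |\langle f^{[r]},\mathcal B_\sigma f\rangle|\le\mathcal W(f^{[r]})^{1/2}
 \Bigl(2\mathcal E(f^{[r-1]})^{1/2}+\lambda^{1/2}\|f^{[r-2]}\|\Bigr),
\]
where terms of negative degree are zero. Apply Lemma \ref{lem:cacc}, multiply by
$z^{2r}$ and sum over $r$. This yields
\[
 \tfrac12\mathcal N'\le\frac\gamma{16}\sum_rrz^{2r}\|f^{[r]}\|^2-\mathcal D
 +2\sqrt{20}\,\varepsilon z\,\mathcal D
 +\sqrt{20}\,\varepsilon z^2(\lambda\mathcal D\mathcal N)^{1/2}.
\]
The first term is at most $\mathcal D/2$ by Lemma \ref{lem:gap}. The third is at
most $\mathcal D/4$ by (ii). The last is at most
$\mathcal D/4+20\varepsilon^2Z^4\lambda\mathcal N$. Therefore
$\mathcal N'\le20\varepsilon^2Z^4(-q')\mathcal N$. By Gr\"onwall's inequality and
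(ii), at $\sigma=t$ we have
$\mathcal N\le\frac43\exp(20\varepsilon^2Z^4q(s))\le4$.
\end{proof}

\section{Static comparison with the tilt}\label{sec:tilt}

\begin{proposition}\label{prop:static}
Suppose that $q=q(t)\le K$, that $Z\ge8$, and that
$\|\Pi v_t^{[r]}\|\le2Z^{-r}$ for all $r$. Put
\[
 \Delta=Z^{-1}+\sqrt q/k+(q/n)^{1/4}.
\]
Then $\|h_t\|_\pi\le C_K$. If $\Delta$ is below a constant depending only on
$K$, then also $\|h_t-g_t\|_\pi\le C_K\Delta$.
\end{proposition}

\begin{proof}
We omit the time index. The function
$\tilde g=\widehat{\Ex_a}=\prod_x(1+a(x)\omega_x)$ is the density of
$\bigotimes_x\mathrm{Bernoulli}(u(x))$ with respect to
$\mathrm{Bernoulli}(\rho)^{\otimes V}$. Hence $g=\tilde g/\E_\pi\tilde g$. By
\eqref{eq:density}, on the slice,
\[
 h-\tilde g=\sum_{r\le k}\alpha_r\bigl(\Pi(G-\Ex_a)^{[r]}\bigr)^\wedge
 +\sum_{r\le k}(\alpha_r-1)\bigl(\Pi\Ex_a^{[r]}\bigr)^\wedge
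 -\bigl((I-\Pi)\Ex_a\bigr)^\wedge .
\]
We bound the three terms in $L^2(\pi)$.

\localheading{First term.}
We have $\Pi(G-\Ex_a)=\sum_{i\ge0,\,j\ge1}\Pi(\Ex_a^{[i]}\,\Pi v^{[j]})$. By
\eqref{eq:product}, \eqref{eq:alpha} and \eqref{eq:alphabound}, the norm of the
first term is at most
\[
 2\sum_{i\ge0,\,j\ge1}(\sqrt2\,e)^{i+j}\frac{K^{i/2}}{\sqrt{i!}}\,Z^{-j}\le C_K/Z .
\]
The same sum with $j\ge0$ shows that $\|h\|_\pi\le C_K$.

\localheading{Second term.}
By \eqref{eq:alphabound}, $|\alpha_r^{1/2}-\alpha_r^{-1/2}|\le2r^2e^r/k$. The norm
of the second term is thus at most
$\frac2k\sum_{r\ge1}r^2e^rq^{r/2}/\sqrt{r!}\le C_K\sqrt q/k$.

\localheading{Third term.}
Since $\sum_xa(x)=0$, we have $\Del\,\Ex_a(B)=-\Ex_a(B)\sum_{x\in B}a(x)$. So
$\Ex_a^{[0]}$ and $\Ex_a^{[1]}$ are harmonic, and
$\|\Del\,\Ex_a^{[r]}\|^2\le r^2q^r/r!$. If $r\le n/4$, then $\Del\,\Add\ge n/2$ in
degree $r-1$ by \eqref{eq:commutator}. In that case
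$\|(I-\Pi)\Ex_a^{[r]}\|^2\le\frac2n\|\Del\,\Ex_a^{[r]}\|^2$. If $r>n/4$, we use
$\|\Ex_a^{[r]}\|^2\le q^r/r!$ instead. Together these give
\[
 \|(I-\Pi)\Ex_a\|^2\le\frac4n\sum_{r\ge2}\frac{r^2q^r}{r!}\le\frac{C_Kq^2}n .
\]
The map $f\mapsto\widehat f$ is an isometry into
$L^2(\mathrm{Bernoulli}(\rho)^{\otimes V})$, and the slice has probability at
least $c/\sqrt n$ under that measure. So the third term has norm at most
$C_Kq\,n^{-1/4}\le C_K(q/n)^{1/4}$.

We have shown that $\|h-\tilde g\|_\pi\le C_K\Delta$. As $\E_\pi h=1$, this
implies $|\E_\pi\tilde g-1|\le C_K\Delta$, and the claim follows.
\end{proof}

\section{Completion of the main proofs}\label{sec:completion}

\subsection{Local equilibrium}

Case (B) requires a pointwise bound on the heat profile that holds on every
graph.

\begin{lemma}[Delocalization of the profile]\label{lem:sup}
Let $k\ge n^\theta$ and $\kappa=\theta^2/320$. For $0\le s\le3t_\circ$,
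\[
 \|a_s\|_\infty\le n^{-8\kappa}e^{\gamma(t_\circ-s)} .
\]
If moreover $\gamma s\ge2$, then
$\|\LR a_s\|_\infty\le3\gamma\,n^{-4\kappa}e^{\gamma(t_\circ-s)}$.
\end{lemma}

\begin{proof}
Fix $x$, and consider the entire function
$F(\zeta)=n^{-1/2}e^{\gamma\zeta}(e^{-\zeta\LR}a_0)(x)$. We must show that
$|F(s)|\le n^{-8\kappa}$. The spectral theorem gives $|F|\le1$ on the right
half-plane. For real $s\ge0$ we have
$\|a_s\|_\infty\le\|a_0\|_\infty\le\sqrt{n/k}$. Hence $|F|\le k^{-1/4}$ on
$[0,s_0]$, where $s_0=(\log k)/(4\gamma)\ge\theta t_\circ/2$. This settles the
case $s\le s_0$.

The map $\zeta\mapsto\sqrt{\zeta^2-s_0^2}$ sends the right half-plane slit along
$(0,s_0]$ conformally onto the right half-plane. The slit corresponds to the
segment $(-is_0,is_0)$. Its harmonic measure seen from $s\in(s_0,3t_\circ]$ is
therefore $\frac2\pi\arcsin(s_0/s)\ge\theta/(3\pi)$. The maximum principle for
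the subharmonic function $\log|F|$ gives
$|F(s)|\le k^{-\theta/(12\pi)}\le n^{-8\kappa}$.

If $\gamma s\ge2$, then
$\|(\LR)^2a_\sigma\|\le\gamma^2e^{-\gamma s}\sqrt n=\gamma^2e^{\gamma(t_\circ-s)}$
for all $\sigma\ge s$. Also $\|a_\sigma\|_\infty\le\|a_s\|_\infty$. Taylor's
formula on $[s,s+\ell]$ gives
\[
 \|\LR a_s\|_\infty\le\frac2\ell\|a_s\|_\infty+\frac\ell2\gamma^2e^{\gamma(t_\circ-s)} .
\]
Take $\ell=n^{-4\kappa}/\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We always have $(q(t)/n)^{1/4}\le e^{-\gamma t/2}$. By Propositions
\ref{prop:weight} and \ref{prop:static}, two things remain. We must show that
$\sqrt{q(t)}/k\le Ce^{-c\gamma t}$, and we must verify (i)--(iii) for some
$Z\ge e^{c\gamma t}$. Throughout, $\gamma t$ is large in terms of $K$ and $\theta$.

\localheading{Case \textup{(A)}.}
Put $t'=(1-\theta)t\ge t_2$. The functions $q(\sigma)$ and
$\|\bar P_\sigma\one_x\|^2$ are log-convex in $\sigma$, being positive
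combinations of exponentials. Hence
\begin{equation}\label{eq:logconvex}
 q(\sigma)\le Kn^{1-\sigma/t}\quad(0\le\sigma\le t),\qquad
 \bar p(\sigma)\le n^{-1}+n^{-\sigma/t'}\quad(\sigma\ge0).
\end{equation}
Also $q(t)\le k^2\bar p(t)/\chi\le2ke^{-2\theta\gamma t}$, which bounds
$\sqrt{q(t)}/k$ as required. Set
\[
 s_1=(1-\theta/8)t,\qquad s=(1-\theta^2/16)t,\qquad
 \varepsilon^2=q(3\theta t/4)/n,\qquad Z=e^{\theta^2\gamma t/512}.
\]
For mean-zero $f$ we have $\|P_{t'}f\|_\infty\le\|f\|/\sqrt n$. Moreover
$\|\LR P_{1/\gamma}\|_{\mathrm{op}}\le\gamma$ and
$s_1-t'-1/\gamma\ge3\theta t/4$. So the bounds in (i) hold on all of $[s_1,t]$.

Next, $\varepsilon^2$ is at most both $Kn^{-3\theta/4}$ and
$e^{-3\theta\gamma t/2}$. A geometric mean with weights $2/3$ and $1/3$ gives
$\varepsilon^2\le Kn^{-\theta/2}e^{-\theta\gamma t/2}$. Since
$q(s_1)\le Kn^{\theta/8}$, we obtain
\begin{equation}\label{eq:small}
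 \varepsilon^2(1+q(s_1))\le2K^2e^{-\theta\gamma t/2}.
\end{equation}
As $s\ge s_1$, this proves (ii).

For (iii), apply Proposition \ref{prop:pair} at time $s$ with the intervals
$[0,s_1]$ and $[s_1,s]$. By \eqref{eq:late} and \eqref{eq:small},
$\|R_{[s_1,s]}\|_{\HS}\le2K$. By \eqref{eq:early}, \eqref{eq:logconvex} and
integration by parts,
\[
 \|R_{[0,s_1]}\|_{\HS}\le1+n^{1-s/t'}
 +\frac{\log n}{t'}\int_0^{s_1}q(\sigma)\,n^{-(s-\sigma)/t'}\dd\sigma .
\]
The middle term is at most $1$. Since $1/t'-1/t=\theta/t'$, the integrand is at
most $Kn^{\theta^2/16}n^{-\theta(s-\sigma)/t'}$. Since $s-s_1\ge\theta t/16$, the
last term is then at most $K/\theta$. Thus $\|M_s\|_{\HS}\le C(K,\theta)$. Now
(iii) follows from $e^{\gamma(t-s)/8}=Z^4$.

\localheading{Case \textup{(B)}.}
If $t\ge2t_\circ$, then (A) holds. So assume $\gamma t\le\log n$; in particular
$n$ is large. We have $\sqrt{q(t)}/k\le\sqrt Ke^{-\theta\gamma t}$. With
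$\kappa=\theta^2/320$, set
\[
 s=(1-2\kappa)t_\circ,\qquad\varepsilon=3n^{-3\kappa},\qquad
 Z=n^{\kappa/64}\ge e^{\kappa\gamma t/64}.
\]
Then $e^{\gamma(t_\circ-s)}=n^\kappa$, so Lemma \ref{lem:sup} gives (i). The bound
$q(s)\le n^{2\kappa}$ gives (ii).

For (iii), split $[0,s]$ into at most $1+\log n$ intervals $I=[s_1,s_2]$ of
length at most $1/\gamma$. Use \eqref{eq:late}, Lemma \ref{lem:sup} and
$\sqrt{q(s_1)}\le e^{\gamma(t_\circ-s_1)}$ to get
\[
 \|R_I\|_{\HS}\le n^{-8\kappa}e^{2\gamma(t_\circ-s_1)-2\gamma(s-s_2)}
 \le e^2n^{-6\kappa}.
\]
So $\|M_s\|_{\HS}\le C(\theta)$. Finally
$e^{\gamma(t-s)/8}\ge n^{\kappa/16}=Z^4$, which gives (iii).
\end{proof}

\subsection{Profiles and examples}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
We first check that $\|m_t\|_\infty/\chi\to0$ uniformly in $S$. Under (A$'$),
\[
 \|m_t\|_\infty\le k\,\bar p(t/2)\le\rho\,e^{-\gamma t/3}.
\]
If (B$'$) holds and (A$'$) fails, then $t\le3t_\circ$, so $n\to\infty$. Lemma
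\ref{lem:sup} with $\theta=1/2$ then gives
$\|m_t\|_\infty/\chi\le\sqrt2\,n^{-7c_0}$.

It suffices to treat a sequence of sources along which
$q(t)\to q_\infty\in[0,\infty]$. Suppose first that $q_\infty<\infty$. By Theorem
\ref{thm:main} with $\theta=1/2$, we have
$d^S(t)=\frac12\E_\pi|g_t-1|+o(1)$, and $g_t$ is bounded in $L^2(\pi)$. Write
\begin{equation}\label{eq:field}
 g_t=\frac{e^X}{\E_\pi e^X},\qquad X=\sum_x\ell(x)(\eta_x-\rho),\qquad
 \ell=\log\frac{u_t}{1-u_t}-\log\frac\rho{1-\rho}.
\end{equation}
Then $\ell=(1+o(1))m_t/\chi$ uniformly in $x$. If $q_\infty>0$, the inequality
$q(t)\le k(\|m_t\|_\infty/\chi)^2$ forces $k\to\infty$. In all cases
\[
 \|\ell\|_\infty\to0,\qquad
 \Var_\pi X=\frac{n\chi}{n-1}\|\ell-J\ell\|^2\to q_\infty .
\]

H\'ajek's theorem \cite{Hajek} states that the sum over a uniform $k$-subset,
with $k,n-k\to\infty$, is asymptotically normal if the largest centered summand
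is negligible compared with the standard deviation of the sum. Hence $X$
converges in law to $X_\infty\sim\mathcal N(0,q_\infty)$; for $q_\infty=0$ this is
trivial. The $g_t$ are uniformly integrable with mean one. This forces
$\E_\pi e^X\to e^{q_\infty/2}$, and
\[
 \tfrac12\E_\pi|g_t-1|\longrightarrow\tfrac12\E|e^{X_\infty-q_\infty/2}-1|
 =2\Phi(\sqrt{q_\infty}/2)-1 .
\]

Now let $q_\infty=\infty$. Fix $K$, and choose $\tilde t>t$ with $q(\tilde t)=K$.
The hypotheses persist at $\tilde t$, so
$d^S(t)\ge d^S(\tilde t)\to2\Phi(\sqrt K/2)-1$. Let $K\to\infty$.
\end{proof}

\begin{remark}[The calibrated tilt]\label{rem:chen}
Chen uses the tilt whose marginals equal $u_t$ exactly. In his setting, its
field and the field $\ell-J\ell$ from \eqref{eq:field} both tend to zero
uniformly, and both are $m_t/\chi+o(1)$ in $\ell^2$ \cite[Lemma 3.4]{Chen}.
Expand the squared $L^2(\pi)$ distance between the two tilts into three
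exponential moments. By \cite[Lemma 3.5]{Chen}, each of them is
$e^{q(t)}+o(1)$, so the distance tends to zero. Thus Theorem \ref{thm:main}
implies the calibrated statement as well.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:torus}]
The eigenvalues of $\LR$ are $\lambda(p)=4\sum_j\sin^2(\pi p_j/N)$, with
representatives $|p_j|\le N/2$. Exactly $2D$ of them equal
$\gamma\asymp N^{-2}$. The other nonzero ones are at least
$\gamma\max(3/2,4|p|^2/\pi^2)$. Therefore, as $\gamma t\to\infty$,
\[
 n\bar p(t)=\sum_{p\ne0}e^{-2t\lambda(p)}=(2D+o(1))e^{-2\gamma t}.
\]
So $t_2=O_D(1/\gamma)$, and (A$'$) applies. Next,
\[
 q^S(t)=\frac1{n\chi}\sum_{p\ne0}e^{-2t\lambda(p)}
 \Bigl|\sum_{x\in S}e^{2\pi ip\cdot x/N}\Bigr|^2
 \le\frac{(2D+o(1))\,k}{1-\rho}\,e^{-2\gamma t}.
\]
If $k=o(n)$, a set $S$ inside a box of side $o(N)$ attains this bound
asymptotically. Hence $q^\star((\log k+s)/(2\gamma))\to2De^{-s}$.
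\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:transitive}]
Let $Y$ be an isotropic Gaussian vector in the $\gamma$-eigenspace. By
transitivity we can scale it so that every $Y(x)$ is standard normal. Then
$\E\|Y\|_1=n\sqrt{2/\pi}$ and $\E\|Y\|\le\sqrt n$. So some unit eigenvector
$\varphi$ has $\|\varphi\|_1^2\ge2n/\pi$.

The function $f=\rho+\frac\rho2(I-J)\operatorname{sgn}\varphi$ takes values in
$[0,1]$ and has sum $k$. It is thus a convex combination of indicators of
$k$-sets. Hence some $S$ satisfies
$\langle\one_S,\varphi\rangle\ge\langle f,\varphi\rangle=\frac\rho2\|\varphi\|_1$.
It follows that
\[
 \frac k{2\pi}e^{-2\gamma t}\le q^\star(t)\le ne^{-2\gamma t}.
\]
This proves the bounds on $t_\star$. It also shows that $t_\star+s/\gamma$
eventually satisfies (A$'$) or (B$'$), so Theorem \ref{thm:profile} applies.
Cutoff follows because $q^\star(t_\star+s/\gamma)$ is at most $e^{-2s}$ for
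$s\ge0$ and at least $e^{-2s}$ for $s\le0$.
\end{proof}

\subsection{The window and the comparison with independent particles}

Write $\mathsf C=\chi M$, so that $\mathsf C(x,y)=-\operatorname{Cov}(\eta_x,\eta_y)$
for $x\ne y$. For a Strong--Rayleigh law on $k$-sets,
\begin{equation}\label{eq:C}
 0\le\mathsf C(x,y)\le u(x)u(y),\qquad\sum_y\mathsf C(x,y)=u(x)(1-u(x)).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:window}]
A Strong--Rayleigh law $\mu$ on $k$-sets is strongly log-concave, so its down--up
walk has spectral gap at least $1/k$ \cite[Theorem 1.1]{ALOV}. Explicitly,
$\Var_\mu f\le k\,\E\Var(f(\eta)\mid B)$, where $B$ is $\eta$ with a uniformly
chosen point removed. A variance is at most the mean square distance to any
constant. So for every function $f$ on subsets,
\begin{equation}\label{eq:poincare}
 \Var_\mu f\le\E_\mu\sum_{x\in\eta}\bigl(f(\eta)-f(\eta\setminus\{x\})\bigr)^2 .
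\end{equation}
In particular $\Var_\mu\sum_x\varphi(x)\eta_x\le\|\varphi\|^2$. We apply these
bounds to $\mu=\mu_t^S$ and to $\pi$. If a statistic has variance at most
$\sigma^2$ under both laws and its means differ by at least $\Delta$, then
Chebyshev's inequality gives $d^S(t)\ge1-8\sigma^2/\Delta^2$.

Assume $d^S(t)\le1-\varepsilon$, and omit the time index. The statistic
$\sum_xm(x)\eta_x$ shows that $\|m\|^2\le8/\varepsilon$. Next consider
\[
 Y=\sum_{x,y}\mathsf C(x,y)(\eta_x-u(x))(\eta_y-u(y)).
\]
By \eqref{eq:C}, $\|\mathsf C\|_{\mathrm{op}}\le1/4$. The two means are
\[
 \E_\mu Y=-\|\mathsf C\|_{\HS}^2,\qquad
 \E_\pi Y=\langle m,\mathsf Cm\rangle-\frac\chi{n-1}\sum_{x,y}\mathsf C(x,y)
 \ge-\tfrac14\|m\|^2-1 .
\]
Removing a particle at $x$ changes $Y$ by $2\sum_y\mathsf C(x,y)(\eta_y-u(y))$.
By \eqref{eq:poincare} and its linear case, both variances are therefore at most
$4\|\mathsf C\|_{\HS}^2+4\|\mathsf Cm\|^2\le4\|\mathsf C\|_{\HS}^2+\|m\|^2$. If
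$\|\mathsf C\|_{\HS}^2>200/\varepsilon$, we could take
$\Delta=\frac12\|\mathsf C\|_{\HS}^2$ and $\sigma^2=5\|\mathsf C\|_{\HS}^2$. This
would give $d^S(t)>1-\varepsilon$, a contradiction.

So both $\|a\|^2$ and $\|M\|_{\HS}$ are $O(1/(\rho\varepsilon))$, and Corollary
\ref{cor:warm} gives the first claim. For $\rho$ bounded below, it yields
$\tmix(\varepsilon)-\tmix(1-\varepsilon)=O_\varepsilon(1/\gamma)$. Hence
$\gamma\tmix(1/4)\to\infty$ implies cutoff. Conversely, $\gamma$ is an eigenvalue
of $L$ on the slice, so $\gamma\tmix(\varepsilon)\ge\log(1/(2\varepsilon))$ for
every $\varepsilon$. Cutoff therefore forces $\gamma\tmix(1/4)\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:oliveira}]
Let $\varepsilon\le1/4$ and $\tau=\tmix^{\mathrm{RW}}(\varepsilon/k)$. We show that
$\tmix(4\varepsilon)\le C\tau$. Fix $S$. For all $s\ge\tau$ and $W\subseteq V$,
\[
 \|m_s\|_\infty\le\varepsilon,\qquad\|m_s\|_1\le2\varepsilon,\qquad
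 \sum_{x\in W}u_s(x)\le\rho|W|+\varepsilon .
\]
Let $\mu=\mu^S_{2\tau}$, with marginals $u$ and pair matrix $\mathsf C$.

\localheading{The pair matrix is nearly flat.}
Multiply \eqref{eq:duhamel} by $\chi$ and split the integral at $\tau$. By
\eqref{eq:Gamma}, the part $s\ge\tau$ has entries summing to at most
$\|m_\tau\|^2\le2\varepsilon$. In the part $s\le\tau$, the total weight
$\chi\int\sum_B\Gamma_s(B)\dd s$ is at most $k/2$. There we use
\eqref{eq:negcor}. The vector $p=P_{2\tau-s}\one_B$ satisfies
$\|p-2/n\|_1\le4\varepsilon/k$, and so $\|p\otimes p-4/n^2\|_1\le16\varepsilon/k$.
Altogether,
\[
 \sum_{x,y}\bigl(\mathsf C(x,y)-2k/n^2\bigr)_+\le10\varepsilon .
\]

\localheading{Flattening the marginals.}
If $\rho\ge\varepsilon$, let $W=\emptyset$. Otherwise let $W$ consist of the
$\lceil\varepsilon/\rho\rceil$ sites where $u$ is largest. Then
$\sum_Wu\le3\varepsilon$, and the average of $u$ over a nonempty $W$ is at most
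$2\rho$. Let $\mu'$ be obtained from $\mu$ by permuting $W$ uniformly at random.
It is Strong--Rayleigh, being a limit of exclusion dynamics on $W$. The
permutation has no effect when $W$ is vacant, so
$\|\mu-\mu'\|_{\TV}\le3\varepsilon$.

The marginals of $\mu'$ satisfy $u'\le2\rho$ and $\|u'-\rho\|_1\le2\varepsilon$.
Hence $\|a'\|^2\le2\varepsilon\rho/\chi\le1$. The matrix $\mathsf C'$ agrees with
$\mathsf C$ outside the rows and columns indexed by $W$. By \eqref{eq:C}, the
entries in those rows and columns sum to at most $6\varepsilon$. Also
$\mathsf C'\le4\rho^2$ entrywise, and all entries sum to at most $k$. Therefore
\[
 \|\mathsf C'\|_{\HS}^2\le k\cdot\frac{2k}{n^2}+4\rho^2\cdot16\varepsilon\le18\rho^2,
 \qquad\text{so that }\|M'\|_{\HS}\le9 .
\]

\localheading{Conclusion.}
Corollary \ref{cor:warm} applied to $\mu'$ gives
$d^S(2\tau+C\gamma^{-1}\log(1/\varepsilon))\le4\varepsilon$. Since
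$\gamma\tau\ge\log(1/(2\varepsilon))\ge\frac12\log(1/\varepsilon)$, the first
claim follows.

For the second claim, suppose that $k$ independent walks are $\varepsilon$-mixed
at time $t$, with $\varepsilon\le1/4$. Let $\delta\le\varepsilon$ be the
worst-case distance of one walk at time $t$. Start all the walks at one site.
The Hellinger affinity $\phi$ of one walk with equilibrium then satisfies
$\phi^k\ge3/4$. Taking the worst site gives $\delta^2\le1-\phi^2\le1/k$. By
submultiplicativity, the distance of one walk at time $8t$ is at most
$(2\delta)^8\le2\varepsilon\cdot(4/k)\cdot2^{-5}=\varepsilon/(4k)$.
\end{proof}

\end{document}
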